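\documentclass[12pt]{article}
\usepackage{mathptmx}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathAlphabet{\mathcal}{OMS}{cmsy}{m}{n}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tnorm}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\let\div\relax
\DeclareMathOperator{\div}{div}
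\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Type~I singularities of the Navier-Stokes equations and the steady Liouville problem in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional Navier-Stokes equations admit a Type~I singularity, in the pointwise or $L^p$ sense, if and only if the steady equations in $\R^4$ admit a non-constant smooth solution approaching a uniform stream at the critical rate. The steady solution is obtained by shadowing a typical orbit of the scaling dynamics, and neither self-similarity nor stability is assumed. Its Dirichlet integral grows like $R^{1/2}$. We also prove a Liouville theorem below this rate.
\end{abstract}

\section{Introduction}
In this paper, we show that the existence of Type~I singularities for the time-dependent Navier-Stokes equations is equivalent to the failure of a Liouville theorem for \emph{steady} flows.

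Koch, Nadirashvili, Seregin, and \v{S}ver\'ak conjectured in~\cite{KNSS} that mild bounded ancient solutions are constant. Their conjecture contains two well-known problems. The first concerns Type~I singularities. Albritton and Barker proved in~\cite{AB} that these exist precisely when there is a non-trivial ancient solution with Type~I decay. Self-similar examples were excluded in~\cite{NRS,Tsai}, and rotated self-similar examples with very slow or very fast rotation in~\cite{PV}. In the opposite direction, Alp\"oge and Buckmaster have recently announced a blow-up for the unforced equations based on a discretely self-similar solution.\footnote{We know of this announcement through the account in~\cite[Section 10.4]{account}. We have not verified it, and our proofs do not use it.} The second problem is to decide which entire steady solutions are constant, see~\cite{Galdi,BGWX}. A steady counterexample must draw energy from infinity and hold its shape forever, whereas a singularity is a transient event. We are not aware of any earlier implication between the two problems.

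There is a familiar analogy between time-dependent flows in three dimensions and steady flows in five, which comes from counting time twice~\cite{Struwe}. Dimension four appears to be much tamer: steady weak solutions are smooth~\cite{Gerhardt}, and those with finite Dirichlet integral are constant~\cite{Galdi}. Nevertheless, it already contains the Type~I problem:

\begin{theorem}\label{thm:main}
Let $3<p<\infty$. The following are equivalent:
\begin{enumerate}[(i)]
\item There exists a suitable weak solution in three dimensions which is singular at the space-time origin and satisfies~\eqref{eq:cp}.
\item There exists such a solution satisfying~\eqref{eq:a}.
\item There exists a non-constant steady flow of Type~I in $\R^4$.
\end{enumerate}
\end{theorem}

Let us explain the terminology. Suitable weak solutions are defined on $Q=B(1)\times]-1,0[$, as in~\cite{CKN,AB}. The two conditions, labeled as in~\cite{AB}, are
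\begin{equation}\label{eq:a}\tag{a}
\esssup_{(x,t)\in Q}\,(|x|+\sqrt{-t})\,|v(x,t)|<\infty,
\end{equation}
\begin{equation}\label{eq:cp}\tag{$\text{c}_p$}
\esssup_{-1<t<0}\,(-t)^{\frac12-\frac{3}{2p}}\norm{v(\cdot,t)}_{L^p(B(1))}<\infty.
\end{equation}
We write points of $\R^4$ as $X=(x,t)$, so that $t$ is a \emph{spatial} coordinate in the steady problem. By a \emph{steady flow}, we mean a smooth solution of
\begin{equation}\label{eq:steady}
-\Delta u+u\cdot\nabla u+\nabla P=0,\qquad \div u=0\qquad\text{in }\R^4,
\end{equation}
such that $u(\cdot,t)-e_4\in L^6(\R^3)$ for almost every $t$. There is no force and no obstacle. We say that $u$ is of \emph{Type~I} if
\begin{equation}\label{eq:dirichlet}
\limsup_{R\to\infty}R^{-\frac12}\int_{\R^3\times]-R,R[}|\nabla u|^2\,dX<\infty
\end{equation}
and
\begin{equation}\label{eq:upstream}
\limsup_{t\to-\infty}|t|^{\frac14}\norm{u(\cdot,t)-e_4}_{L^6(\R^3)}<\infty.
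\end{equation}
The flows we construct also satisfy
\begin{equation}\label{eq:extra}
\int_{\R^3\times]-R,R[}|u-e_4|^4\,dX\le CR\quad(R\ge1),\qquad
\lim_{|X|\to\infty,\ t\le T}u(X)=e_4\quad(T\in\R).
\end{equation}

The main implication is (ii)$\Rightarrow$(iii). At large scales, a uniform stream turns the coordinate $t$ into time, and~\eqref{eq:steady} becomes an elliptic regularization, in the spirit of Lions~\cite{Lions}, of the three-dimensional equations. We place a collapsing solution upstream and let the four-dimensional equations resolve its singularity. There are two difficulties.

First, the collapsing solution may be unstable, or even chaotic, in similarity variables. We replace it by a typical point of an ergodic measure for the scaling and invert the linearized equations by the Lyapunov-Perron method.\footnote{For spectral decompositions around a fixed self-similar profile, compare Jia and \v{S}ver\'ak~\cite{JS}.} Second, the flow downstream of the singularity is not perturbative, and it acts back on the upstream flow through the pressure. We control it by a splitting of Calder\'on type~\cite{Calderon} at every scale. A fixed point argument joins the two regions.

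The implication (i)$\Rightarrow$(ii) also appears to be new. Whether~\eqref{eq:cp} implies~\eqref{eq:a} for a given solution was left open in~\cite{AB}. We show that it does for a nearly minimal singular ancient solution.

We also prove that the rate in~\eqref{eq:dirichlet} cannot be lowered:

\begin{theorem}\label{thm:liouville}
There exists an absolute constant $\e_*>0$ such that every steady flow in $\R^4$ satisfying
\[
\limsup_{R\to\infty}R^{-\frac12}\int_{\R^3\times]-R,R[}|\nabla u|^2\,dX\le\e_*
\]
is constant.
\end{theorem}

A discretely self-similar solution in $C(]-\infty,0[;L^p)$ satisfies the bound in~\eqref{eq:cp} globally. Hence, we have the following.

\begin{corollary}\label{cor:dss}
If there exists a non-trivial backward discretely self-similar solution in $C(]-\infty,0[;L^p(\R^3))$ for some $3<p<\infty$, then there exists a non-constant steady flow in $\R^4$ satisfying~\eqref{eq:dirichlet}--\eqref{eq:extra}. In that case, the smallness in Theorem~\ref{thm:liouville} cannot be removed.
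\end{corollary}

Our results fall short of the conjecture for bounded steady solutions. We do not prove that our flows remain bounded as $t\to+\infty$, see Remark~\ref{rmk:end}, and we say nothing about steady flows in $\R^3$.

\section{Preliminaries}\label{sec:prelim}
In this section, we collect what we need about ancient solutions and the Oseen system. We write $\rho=|x|+\sqrt{|t|}$, and $\norm{\cdot}_s$ denotes the norm of $L^s(\R^3)$. Our convention for tensors is $\nabla\cdot(a\otimes c)=\p_j(a_jc)$.

Let $\cT_p$ be the class of distributional Navier-Stokes solutions on $\R^3\times]-\infty,0[$ with
\[
N_p(v)=\esssup_{t<0}\,(-t)^{\frac12-\frac3{2p}}\norm{v(\cdot,t)}_p<\infty.
\]
By the subcritical theory~\cite{FJR}, these solutions are mild and smooth, they are unique forward in time, and $\sqrt{-t}\,|v|\le C(N_p(v))$, with corresponding bounds on derivatives. We use the following facts from~\cite[Lemma 2.2, Proposition 2.3, Lemma 2.5, and the proof of Theorem 3.1]{AB}. The persistence of singularities is due to Rusin and \v{S}ver\'ak~\cite{RS}.

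\begin{proposition}[Compactness and persistence]\label{pro:persistence}
Every $v\in\cT_p$ is a suitable weak solution up to $t=0$. Let $(v_k)$ be either a sequence in $\cT_p$ with $N_p(v_k)$ bounded, or a sequence of rescalings $\lambda_kv(\lambda_kx,\lambda_k^2t)$, $\lambda_k\to0$, of a suitable weak solution satisfying~\eqref{eq:cp}. Then a subsequence converges in $L^3_{\rm loc}(\R^3\times]-\infty,0])$ to an element of $\cT_p$. If $|v_k(z_k)|\to\infty$ at points $z_k\to(x_0,0)$, then the limit is singular at $(x_0,0)$.
\end{proposition}

The next lemma is a minimal element argument in the spirit of Kenig and Merle~\cite{KM}.

\begin{lemma}[Pointwise decay]\label{lem:minimal}
If $\cT_p\ne\{0\}$, then there exist $M>0$ and $v\in\cT_p$, singular at the origin, with $|v|\le M/\rho$.
\end{lemma}
\begin{proof}
Zooming out on a non-zero element produces one that is singular at the origin. Let $N_*$ be the infimum of $N_p$ over all such singular elements. We claim that there exists $\kappa>0$ such that, if $N_p(v)\le N_*+1$, $x_0\in\R^3$, and $r>0$, then
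\begin{equation}\label{eq:concentration}
\sup_{B(x_0,r)\times]-r^2/4,0[}|v|>\frac{\kappa}{r}
\quad\Longrightarrow\quad
r^{1-\frac3p}\norm{v(\cdot,-r^2)}_{L^p(B(x_0,\kappa r))}\ge\frac1\kappa.
\end{equation}
Otherwise, normalize $x_0=0$, $r=1$, and take counterexamples with $\kappa\to\infty$. Their limit vanishes at time $-1$, and hence afterward. By Proposition~\ref{pro:persistence}, it is also singular, which is absurd.

Choose $v$ singular at the origin with $N_p(v)\le N_*+1$ and $N_p(v)^p<N_*^p+\kappa^{-p}$. Suppose that $\rho|v|\to\infty$ along points $(x_k,t_k)$, and let $r_k=|v(x_k,t_k)|^{-1}$. Then $\sqrt{-t_k}\le Cr_k$ and $|x_k|/r_k\to\infty$. Thus,~\eqref{eq:concentration} applies at $x_k$ for all $r\ge C'r_k$. Rescale $v$ about the origin by $\lambda_k=\sqrt{r_k|x_k|}$. At each fixed rescaled time, the ball in~\eqref{eq:concentration} escapes to infinity. Therefore, a limit $\bar v$ satisfies $N_p(\bar v)^p\le N_p(v)^p-\kappa^{-p}<N_*^p$. Since $\bar v$ is singular at the origin, this is a contradiction.
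\end{proof}

Let $v$ be as in the lemma, with pressure $q=(-\Delta_x)^{-1}\div_x\div_x(v\otimes v)$. Then
\begin{equation}\label{eq:vbounds}
\norm{v\otimes v}_2+\norm{q}_2+\norm{\nabla_xv}_2+|t|^{\frac12}\norm{\p_tv}_2+|t|\,\norm{\p_tq}_2\le C|t|^{-\frac14}.
\end{equation}
Indeed, smoothing in $L^4$ gives $\norm{\nabla_x^k(v\otimes v)}_2\le C_k|t|^{-1/4-k/2}$. Duhamel's formula holds from time $-\infty$, and splitting the integral at time $2t$ gives $\norm{\nabla_x^kv}_2\le C_k|t|^{1/4-k/2}$ for $k\ge1$. The remaining bounds follow from the equation. Moreover,~\eqref{eq:concentration} and $|v|\le M/\rho$ imply
\begin{equation}\label{eq:lower}
\norm{v(\cdot,t)}_2^2\ge c|t|^{\frac12}.
\end{equation}

We will use the multiplicative ergodic theorem for quasi-compact cocycles, with its tempered estimates, in the following form. See~\cite{Thieullen} and~\cite[Chapter 4]{LianLu}.

\begin{proposition}[Tempered dichotomy]\label{pro:met}
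Let $\sigma$ be a homeomorphism of a compact metric space $\Omega$, with an ergodic invariant probability measure. Let $\omega\mapsto T(\omega)$ be a norm-continuous family of injective operators on a separable Hilbert space, each the sum of a compact operator and an operator of norm at most one. For $m\ge n\ge0$, write $T_{n,m}=T(\sigma^n\omega)\cdots T(\sigma^{m-1}\omega)$. Then, for every $\gamma>0$ outside a countable set, every $\eta>0$, and almost every $\omega$, there exist $C>0$ and finite rank projections $\Pi_n$ such that $T_{n,m}\Pi_m=\Pi_nT_{n,m}$, the operator $T_{n,m}$ is invertible between their ranges, and
\[
\norm{T_{n,m}(I-\Pi_m)}\le Ce^{\eta m+\gamma(m-n)},\qquad
\norm{T_{n,m}^{-1}\Pi_n}\le Ce^{\eta m-\gamma(m-n)}.
\]
\end{proposition}

We now turn to steady flows. For $0\le\e\le1$, let $\nabla_\e=(\nabla_x,\e\p_t)$ and $\cO_\e=\p_t-\nabla_\e\cdot\nabla_\e$. When $\e>0$, the field $u=e_4+\e U(\e x,\e^2t)$ solves~\eqref{eq:steady} if and only if
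\begin{equation}\label{eq:scaled}
\cO_\e U+\nabla_\e\cdot(U\otimes U)+\nabla_\e P=0,\qquad\nabla_\e\cdot U=0,
\end{equation}
after rescaling the pressure. We call a field \emph{solenoidal} if $\nabla_\e\cdot U=0$. Three-dimensional fields are given a zero fourth component. Thus, a divergence-free field $v$ is solenoidal, and it remains so after multiplication by any function of $t$. On $\R^4$ or a half-space $\{t<T\}$, the Sobolev inequality reads
\begin{equation}\label{eq:sobolev}
\norm{f}_{L^4}^2\le C\e^{-\frac12}\norm{\nabla_\e f}_{L^2}^2.
\end{equation}

Let $\mathbb P_\e$ be the projection onto solenoidal fields, and define
\[
\cK_\e F=-\cO_\e^{-1}\mathbb P_\e\nabla_\e\cdot F,\qquad
\cP_\e F=(-\nabla_\e\cdot\nabla_\e)^{-1}\nabla_\e\cdot\nabla_\e\cdot F.
\]
Here, $\cK_0$ is the usual Duhamel operator. Its kernel is supported in $t>0$ and bounded by $C\rho^{-4}$. Since $\cO_1^{-1}=\int_0^\infty e^{s\Delta}e^{-s\p_t}\,ds$, the kernel of $\cK_1$ is bounded by $C\int_0^\infty(|x|+|t-s|+\sqrt s)^{-5}\,ds$. Hence,
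\begin{equation}\label{eq:kernel}
|\cK_1(X)|\le C\begin{cases}|X|^{-3},&|X|\le1,\\ \rho^{-4},&|X|\ge1,\end{cases}
\qquad\text{and}\qquad|\cK_1(X)|\le C|X|^{-4}\ \text{ for }t<0.
\end{equation}

Let $J_R=\R^3\times]-R^2,R^2[$ for $R\ge1$. Let $Y$ and $Y'$ be the $L^2$ spaces on $\{t<-1\}$ with weights $|t|^{-2/3}$ and $|t|^{-3/5}$, respectively, so that $L^2\subset Y'\subset Y$. We denote by $\tnorm F$ the infimum of all $\Lambda$ for which $F=F'+F''$, where $F''=0$ for $t<1$ and, for all $R\ge1$,
\[
\norm{F'}_{L^2(J_R)}\le\Lambda R^{\frac12},\qquad\norm{F''}_{L^2(J_R)}\le\Lambda R,\qquad\norm{F''}_{L^1(J_R)}\le\Lambda R^3.
\]

\begin{lemma}[Oseen estimates]\label{lem:oseen}
Let $0<\e\le1$.
\begin{enumerate}[(1)]
\item Suppose that $U$ is solenoidal, $\cO_\e U+\nabla_\e\cdot F+\nabla_\e P=0$ in $\R^4$, $\norm F_{L^2(J_R)}=O(R)$, and the mean of $|U|$ over $\{\rho<R\}$ tends to zero. Then $U=\cK_\e F$.
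\item With $C$ independent of $\e$, we have $\norm{\cK_\e-\cK_0}_{L^2\to L^2}\le C\e$ and
\[
R^{-1}\norm{\cP_\e F}_{L^2(J_R)}+\norm{\cP_\e F}_{Y'}+\e^{-1}\norm{(\cK_\e-\cK_0)F}_{Y'}\le C\tnorm F.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By~\eqref{eq:kernel}, the convolution $\cK_\e F$ converges in $L^1_{\rm loc}$, and the mean of its modulus over $\{\rho<R\}$ is $O(R^{-1/2})$. The difference $U-\cK_\e F$ is a tempered solution of the homogeneous Oseen system. Its Fourier transform is supported at the origin, so it is a polynomial, and therefore zero.

(2) Let $\omega=(\xi,\tau)$ be dual to $(x,t)$. The symbol of $\cK_1$ is $n(\omega)/(i\tau+|\omega|^2)$, where $n$ is smooth away from zero and homogeneous of degree one. Hence, the symbol of $\cK_1-\cK_0$ is
\[
m(\xi,\tau)=\frac{n(\xi,\tau)-n(\xi,0)}{i\tau+|\omega|^2}-\frac{\tau^2\,n(\xi,0)}{(i\tau+|\omega|^2)(i\tau+|\xi|^2)}.
\]
Since $n$ is Lipschitz, $|m|+|\tau\p_\tau m|\le C$. The symbol of $\e^{-1}(\cK_\e-\cK_0)$ is $m(\e\xi,\e^2\tau)$. It satisfies the same bound, as does the symbol of $\cP_\e$. We apply the weighted Marcinkiewicz theorem~\cite{Kurtz} in $t$ for each $\xi$. This shows that both operators are uniformly bounded on $L^2$, with or without the $A_2$ weight $(1+|t|)^{-3/5}$, and settles the contribution of $F'$.

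The kernel of $\cP_\e$ is bounded by $C\e^{-1}(|x|+|t|/\e)^{-4}$. By~\eqref{eq:kernel}, so is the kernel of $\e^{-1}(\cK_\e-\cK_0)$ when $t<0$. The $L^2(\R^3)$ norm of this function is at most $C|t|^{-5/2}$. Thus, at each $t<-1$, the contribution of $F''$ has $L^2(\R^3)$ norm at most
\[
C\int_1^\infty(s+|t|)^{-\frac52}\norm{F''(\cdot,s)}_1\,ds\le C\Lambda|t|^{-1}.
\]
Finally, to estimate $\cP_\e F''$ on $J_R$, use the $L^2$ bound for the part of $F''$ in $J_{2R}$ and the kernel bound for the rest.
\end{proof}

We also recall that $H^1_{\rm loc}$ solutions of~\eqref{eq:steady} are smooth~\cite{Gerhardt}. Moreover, $U=u-e_4$ satisfies
\begin{equation}\label{eq:small}
|U(X)|\le C\norm U_{L^4(B(X,1))}\quad\text{whenever the right-hand side is sufficiently small.}
\end{equation}
This follows from the interior Stokes estimates without pressure~\cite{ST}. One uses them first in $W^{1,3}\subset L^{12}$, where the nonlinearity is absorbed, and then in $W^{1,6}\subset L^\infty$.

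\section{Proof of Theorem~\ref{thm:main}}
We begin by selecting a solution around which the linearized equations can be solved. Given $v$, we write
\[
\cS\psi=\mathbf 1_{\{t<-1\}}(v\otimes\psi+\psi\otimes v).
\]

\begin{lemma}[Right inverse]\label{lem:inverse}
If $\cT_p\ne\{0\}$, then there exists $v$ as in Lemma~\ref{lem:minimal} with the following property. For all sufficiently small $\e$, there is a linear operator $\mathcal R_\e\colon Y'\to Y$, bounded uniformly in $\e$, such that $\psi=\mathcal R_\e g$ satisfies $\psi-\cK_\e\cS\psi=g$ on $\{t<-1\}$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of all $v\in\cT_p$ which are singular at the origin and satisfy $|v|\le M/\rho$. By Proposition~\ref{pro:persistence} and Lemma~\ref{lem:minimal}, it is non-empty and compact under locally uniform convergence in $\{t<0\}$. The map $(\sigma v)(x,t)=2v(2x,4t)$ is a homeomorphism of $\Omega$, so it has an ergodic invariant probability measure.

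Let $S_v(t,s)$ be the evolution operator on $L^2(\R^3;\R^4)$ of
\begin{equation}\label{eq:linearized}
\p_tw-\Delta_xw+\mathbb P_0\nabla_0\cdot\cS w=0.
\end{equation}
Define $T(v)=S_v(-1,-4)\mathcal D$, where $\mathcal Df=2^{-3/2}f(\cdot/2)$ is unitary. This operator is injective by backward uniqueness~\cite{BT}, since $\norm{\p_tw-\Delta_xw}_2\le C\norm w_{H^1}$. It is norm-continuous in $v$, because convergence in $\Omega$ is uniform on $\R^3\times[-4,-1]$. By the Aubin-Lions lemma and the spatial decay of $v$, the map $w(-4)\mapsto\cS w$ is compact into $L^2(\R^3\times]-4,-1[)$. Hence, $T(v)-e^{3\Delta_x}\mathcal D$ is compact.

Choose an admissible $\gamma$ and $\eta>0$ with $\frac13\log2<\gamma-\eta<\gamma+\eta<\frac25\log2$, and fix $v$ for which Proposition~\ref{pro:met} holds.

Let $\norm g_{Y'}\le1$. We seek $\mathcal R_0g=g+w$, where $w$ solves~\eqref{eq:linearized} with right-hand side $-\mathbb P_0\nabla_0\cdot\cS g$. The $L^2$ norm of $\cS g$ on $\R^3\times]-4^{n+1},-4^n[$ is at most $C2^{-2n/5}$. In terms of $w_n=\mathcal D^{-n}w(-4^n)$, the equation becomes
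\[
w_n=T(\sigma^nv)\,w_{n+1}+f_n,\qquad n\ge0,
\]
where $f_n$ is linear in $g$ and $\norm{f_n}_2\le C2^{-2n/5}$ by the energy estimate. A solution is
\[
w_n=\sum_{m\ge n}T_{n,m}(I-\Pi_m)f_m-\sum_{0\le m<n}T_{m,n}^{-1}\Pi_mf_m,
\]
and $\norm{w_n}_2\le Ce^{-(\gamma-\eta)n}$. The energy estimate extends this bound to intermediate times. Hence, $\norm w_Y\le C$ and $w(t)\to0$ in $L^2$ as $t\to-\infty$, so that $w=\cK_0\cS(g+w)$. This defines $\mathcal R_0$.

Since $\cS\colon Y\to L^2$ is bounded, Lemma~\ref{lem:oseen} shows that $(\cK_\e-\cK_0)\cS\mathcal R_0$ has norm $O(\e)$ on $Y'$. We set $\mathcal R_\e=\mathcal R_0\big(I-(\cK_\e-\cK_0)\cS\mathcal R_0\big)^{-1}$.
\end{proof}

The next proposition is the heart of the paper.

\begin{proposition}[Continuation through the singularity]\label{pro:construction}
Let $v$ be as in Lemma~\ref{lem:inverse}. For all sufficiently small $\e>0$, there exists a solution $U\in H^1_{\rm loc}(\R^4)$ of~\eqref{eq:scaled} satisfying
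\[
U-v\in Y,\qquad\nabla_\e(U-v)\in L^2(\{t<-1\}),\qquad
\sup_{R\ge1}R^{-\frac12}\big(\norm{\nabla_\e U}_{L^2(J_R)}+\norm U_{L^4(J_R)}\big)<\infty.
\]
\end{proposition}
\begin{proof}
We will choose parameters $\delta,h\in]0,1[$, $K\ge1$, and $\e$, in this order. Constants $C$ depend only on $v$. Constants $C_*$ may also depend on $\delta,h,K$, but not on $\e$. Throughout, $R,L\in\{1,2,4,\dots\}$.

\emph{Step 1: A convex set.} Define
\[
V_R(\cdot,t)=v(\cdot,-\max\{R^2,|t|\}),\qquad q_R(\cdot,t)=q(\cdot,-\max\{R^2,|t|\}).
\]
Then $V_R$ is solenoidal and $|V_R|\le M/R$. The difference $V_R-V_1$ is supported in $\overline{J_R}$, and $\norm{V_R-V_1}_2\le CR^{1/2}$ by~\eqref{eq:vbounds}.

We use the following non-increasing Lipschitz weights. Let $\zeta_0=|t|^{1/3}$ for $t\le-1$, let $\zeta_0=0$ for $t\ge-1+h$, and interpolate linearly. Let $\zeta_R(t)=\zeta(t/R^2)$, where
\[
\zeta=1\ \text{ for }t\le-1,\qquad\zeta=\tfrac12(1-t)e^{-8M^2(t+1)}\ \text{ for }|t|\le1,\qquad\zeta=0\ \text{ for }t\ge1.
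\]
For $j=0$ or $j=R$, put
\[
E_j(Z)=\int_{\R^4}|\zeta_j'||Z|^2+\zeta_j|\nabla_\e Z|^2\,dX.
\]
Let $\cC$ be the set of solenoidal $B\in H^1_{\rm loc}(\R^4)$ with
\begin{equation}\label{eq:convexset}
E_0(B-V_1)\le\delta^2,\qquad E_R(B-V_R)\le K^2R\quad\text{for all }R.
\end{equation}
It is convex and contains $V_1$ when $K$ is large. We also define
\[
[B]=\norm{B-v}_Y+\norm{\nabla_\e(B-v)}_{L^2(t<-1)}+\sup_R\big(R^{-\frac32}\norm{B-V_1}_{L^2(J_R)}+R^{-\frac12}\norm{\nabla_\e B}_{L^2(J_R)}\big).
\]
Since $\zeta_{2R}\ge c$ and $|\zeta_{2R}'|\ge cR^{-2}$ on $J_R$, every field $B$ satisfies
\begin{equation}\label{eq:bracket}
[B]^2\le C\big(1+E_0(B-V_1)+\sup_RR^{-1}E_R(B-V_R)\big).
\end{equation}
In particular, $[B]\le C_*$ on $\cC$, and $\cC$ is compact in $L^2_{\rm loc}$. By~\eqref{eq:sobolev},
\begin{equation}\label{eq:L4}
\norm{B-v}_{L^4(t<-1)}+R^{-\frac12}\norm{B-V_1}_{L^4(J_R)}\le C\e^{-\frac14}(1+[B]).
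\end{equation}
A dyadic decomposition in $t$ gives $\norm{V_1\otimes(B-V_1)}_{L^2(J_R)}\le CR^{1/2}[B]$. Hence, for any two fields $B$ and $U$, each of the tensors
\begin{equation}\label{eq:products}
(B-V_1)\otimes(U-V_1),\qquad B\otimes(U-V_1),\qquad B\otimes U
\end{equation}
has $\tnorm\cdot$ norm at most $C\e^{-1/2}(1+[B])(1+[U])$. Here, we take $F''=\mathbf 1_{\{t>1\}}(B-V_1)\otimes(U-V_1)$. The same bound holds after restriction to any interval in $t$.

\emph{Step 2: The upstream correction.} Given $B\in\cC$, define the solenoidal field $b=B-\mathbf 1_{\{t<-1\}}v$ and
\[
G=\mathbf 1_{\{t<-1\}}v\otimes v+b\otimes b.
\]
Since $\cK_0$ is causal and $v=\cK_0(v\otimes v)$, on $\{t<-1\}$ we have
\[
g:=\cK_\e G-v=(\cK_\e-\cK_0)G+\cK_0(b\otimes b).
\]
The first term has $Y'$ norm at most $C_*\e^{1/2}$, by Lemma~\ref{lem:oseen} and~\eqref{eq:products}. For the second, Plancherel's theorem shows that $\cK_0\colon L^1_tL^2_x\to L^2_tL^2_x$ is bounded, and
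\[
\int_{-\infty}^{-1}\norm b_4^2\,dt\le C\int_{-\infty}^{-1}\big(|t|^{-\frac23}\norm b_2^2\big)^{\frac14}\big(|t|^{\frac13}\norm{\nabla_xb}_2^2\big)^{\frac34}\,dt\le C\delta^2.
\]
Thus, $\psi=\mathcal R_\e g$ satisfies
\begin{equation}\label{eq:psi}
v+\psi=\cK_\e(G+\cS\psi)\ \text{ on }\{t<-1\},\qquad\norm\psi_Y\le C\delta^2+C_*\e^{\frac12}\le1,
\end{equation}
provided that $\delta$ and $\e$ are small.

\emph{Step 3: A linear problem.} We claim that, for suitable parameters and every $B\in\cC$, there exists $U\in\cC$ solving
\begin{equation}\label{eq:linear}
\cO_\e U+\nabla_\e\cdot\Sigma+\nabla_\e P=0,\qquad
\Sigma=\begin{cases}v\otimes v+\cS\psi+b\otimes(U-v),&t<-1,\\ B\otimes U,&t>-1.\end{cases}
\end{equation}
On $\{t<R^2\}$, this equation is equivalent to the following one for $Z_R=U-V_R$ and $\pi_R=P-q_R$:
\begin{equation}\label{eq:ZR}
\cO_\e Z_R+b\cdot\nabla_\e Z_R+\nabla_\e\pi_R=\nabla_\e\cdot F_R-\e\,\p_tq_R\,e_4.
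\end{equation}
Here, with $I_3={\rm diag}(1,1,1,0)$,
\[
F_R=\e\,e_4\otimes\p_tV_R+\begin{cases}
-\cS\psi,&t<-R^2,\\
\nabla_0V_R-q_RI_3-v\otimes v-\cS\psi-b\otimes(V_R-v),&-R^2<t<-1,\\
\nabla_0V_R-q_RI_3-B\otimes V_R,&-1<t<R^2.
\end{cases}
\]
We extend $F_R$ by zero for $t>R^2$.

To estimate $F_R$, use~\eqref{eq:vbounds} and $|v|\le M|t|^{-1/2}$, and write $B=V_R+(B-V_R)$ in the last line. Notice that $\zeta_0\le h|\zeta_0'|$ for $t>-1$, and $8M^2\zeta_R\le R^2|\zeta_R'|$ on $J_R$. It follows from~\eqref{eq:convexset} and~\eqref{eq:psi} that
\[
\int\zeta_0|F_1|^2\le C\delta^4+Ch+C_*\e,\qquad
\int\zeta_R|F_R|^2\le CR+\tfrac14K^2R,\qquad
\int|F_R|^2\le C_*R.
\]
We now fix $\delta$ and $h$ small, and $K$ large, so that for small $\e$,
\begin{equation}\label{eq:forcing}
\int\zeta_0|F_1|^2\le\tfrac12\delta^2,\qquad\int\zeta_R|F_R|^2\le\tfrac12K^2R.
\end{equation}

To construct $U$, fix $L$ and let $\mu=L^{-4}$. The Galerkin method provides a solenoidal $Z_L\in H^1(\R^4)$ which solves~\eqref{eq:ZR} on all of $\R^4$, with $R=L$ and with $\mu Z_L$ added to the left-hand side. Set $U=V_L+Z_L$ and $P=\pi_L+q_L$, and let $\cM=1+[U]$, which is finite. For $R\le L$, equation~\eqref{eq:ZR} then holds on $\{t<R^2\}$ with the same extra term $\mu Z_L$. We may take
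\[
\pi_L=\cP_\e\big(b\otimes Z_L-F_L+q_L\,e_4\otimes e_4\big).
\]
Indeed, the difference of the two sides is a harmonic polynomial whose gradient belongs to $H^{-1}$ on slabs, so it is constant. The tensor in parentheses equals $\Sigma$ for $t<L^2$ and $B\otimes(U-V_1)$ for $t>L^2$, up to terms bounded in $L^2(\R^3)$ by $C(1+|t|)^{-1/4}$. Therefore, Lemma~\ref{lem:oseen} and~\eqref{eq:products} give
\begin{equation}\label{eq:pressure}
\norm P_Y+\sup_RR^{-1}\norm P_{L^2(J_R)}\le C_*\e^{-\frac12}\cM.
\end{equation}
The same holds for each $\pi_R$. None of the constants depends on $L$.

Let $R\le L$ and $j=R$, or let $R=1$ and $j=0$. Testing the equation for $Z_R$ with $2\zeta_jZ_R$, we obtain
\begin{equation}\label{eq:energy}
\begin{aligned}
E_j(Z_R)\le{}&\int\zeta_j|F_R|^2+\mu\int\zeta_j|V_L-V_R|^2+2\e\int\zeta_j|\p_tq_R||Z_R|\\
&+2\e\int|\zeta_j'||Z_R|\big(|\nabla_\e Z_R|+|F_R|+|b||Z_R|+|\pi_R|\big).
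\end{aligned}
\end{equation}
To justify this, first insert a cutoff supported in $\{t>-2n\}$ and equal to one on $\{t>-n\}$. The computation is then valid because $Z_R\in H^1$, $b\in L^4$, and $\pi_R\in L^2$ on slabs. The additional terms vanish as $n\to\infty$, since $Z_R$ and the functions in parentheses belong to $Y$.

The second term on the right is at most $C\mu L^{11/3}=CL^{-1/3}$. The third is at most $C\e\cM$, by~\eqref{eq:vbounds} and $\norm{U-v}_Y\le\cM$. By~\eqref{eq:L4} and~\eqref{eq:pressure}, the expression in parentheses has $L^2(J_R)$ norm at most $C_*\e^{-1/2}R\cM$. When $R=1$, its $Y$ norm obeys the same bound. Hence, the last term is at most
\[
C_*\,\e\cdot R^{-2}\cdot R^{\frac32}\cM\cdot\e^{-\frac12}R\cM=C_*\e^{\frac12}R^{\frac12}\cM^2.
\]
Together with~\eqref{eq:forcing}, this gives
\begin{equation}\label{eq:closing}
\begin{aligned}
E_0(U-V_1)&\le\tfrac12\delta^2+C_*\e^{\frac12}\cM^2+CL^{-\frac13},\\
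R^{-1}E_R(U-V_R)&\le\tfrac12K^2+C_*\e^{\frac12}\cM^2+CL^{-\frac13}\qquad(R\le L).
\end{aligned}
\end{equation}
When $R>L$, we instead test the equation for $Z_L$ with $2\zeta_RZ_L$. The damping has a good sign, $\int|F_L|^2\le C_*R$, and the term containing $\p_tq_L$ is at most $C\e\cM\log(2R)$. The last term is estimated as before. Since $E_R(V_L-V_R)\le CR$, we find
\[
R^{-1}E_R(U-V_R)\le C_*+C_*\e^{\frac12}\cM^2\qquad(R>L).
\]
Now~\eqref{eq:bracket} yields $\cM^2\le C_*+C_*\e^{1/2}\cM^2$, so $\cM\le C_*$ for small $\e$. We pass to a weak limit as $L\to\infty$. The limit solves~\eqref{eq:linear}, and by~\eqref{eq:closing}, it belongs to $\cC$ when $\e$ is small. This proves the claim.

\emph{Step 4: The fixed point.} Let $\Phi(B)$ be the set of solutions of~\eqref{eq:linear} in $\cC$. It is non-empty and convex. Suppose that $B_k\to B$ in $\cC$. Then $G_k\to G$ in $L^1_{\rm loc}$ with a uniform growth bound, so $g_k\to g$ in distributions by~\eqref{eq:kernel}. Hence, $g_k\rightharpoonup g$ in $Y'$ and $\psi_k\rightharpoonup\psi$ in $Y$. It follows that $\Phi$ has closed graph. The Kakutani-Fan-Glicksberg theorem provides $U\in\Phi(U)$.

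When $B=U$, we have $\Sigma=G+\cS\psi$, and Lemma~\ref{lem:oseen}(1) gives $U=\cK_\e(G+\cS\psi)$. Comparing with~\eqref{eq:psi}, we find that $\psi=U-v$ on $\{t<-1\}$. Consequently, $\Sigma=U\otimes U$, and $U$ solves~\eqref{eq:scaled}. The stated bounds follow from $[U]\le C_*$ and~\eqref{eq:L4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly, (ii) implies (i). Zooming in on the singularity and using Proposition~\ref{pro:persistence}, we see that (i) implies $\cT_p\ne\{0\}$. By Lemma~\ref{lem:minimal}, this in turn implies (ii). It remains to compare these statements with (iii).

\textbf{Forward direction}. Suppose that $\cT_p\ne\{0\}$, and let $U$ be given by Proposition~\ref{pro:construction}. We have $U-v\in Y$, whereas $v\notin Y$ by~\eqref{eq:lower}. Thus, $U\not\equiv0$. We rescale $U$ and $v$ so that $\e=1$. Then $u=e_4+U$ is a non-constant steady flow satisfying~\eqref{eq:dirichlet}. The $L^4$ bound and~\eqref{eq:small} give~\eqref{eq:extra}, since $U\in L^4(\{t<T\})$ for every $T$.

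We verify~\eqref{eq:upstream}. Let $y(t)=\norm{(U-v)(\cdot,t)}_6$. Then $y^2$ is integrable near $-\infty$. Moreover, $y(t)\to0$ as $t\to-\infty$, as one sees by summing the sixth power of~\eqref{eq:small} over unit cubes. By~\eqref{eq:kernel},
\[
k(t):=\norm{\cK_1(\cdot,t)}_{6/5}\le C\min\{|t|^{-\frac12},|t|^{-\frac34}\}.
\]
Recall that $U=\cK_1(U\otimes U)$, $\norm v_6\le C|t|^{-1/4}$, and $\int_{-R}^R\norm U_6^2\,dt\le CR^{1/2}$. For very negative $t$, Young's inequality gives
\[
y(t)\le C|t|^{-\frac14}+C\int_{2t}^{t/2}k(t-s)\,y(s)^2\,ds\le C|t|^{-\frac14}+\tfrac12\sup_{s\le t/2}y(s).
\]
In the last step, we used $k\in L^1+L^2$ and the smallness of $y$ in $L^\infty\cap L^2$. Iterating this inequality yields $y(t)\le C|t|^{-1/4}$, as desired.

\textbf{Reverse direction}. Suppose that (ii) fails, so that $\cT_6=\{0\}$. Let $u=e_4+U$ be a steady flow of Type~I. We zoom out by setting $U^r(x,t)=rU(rx,r^2t)$, which solves~\eqref{eq:scaled} with $\e=1/r$.

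As $r\to\infty$, on compact subsets of $\{t<0\}$, the fields $U^r$ are bounded in $L^\infty_tL^6_x$, and $\nabla_\e U^r$ is bounded in $L^2$. The pressures $P^r$ are bounded in $L^1$ there, by~\eqref{eq:Dbounds} below. The equation says that
\[
\p_t\big[U^r+\e\,(U^r_4U^r+P^re_4-\e\,\p_tU^r)\big]
\]
is the spatial divergence of a family bounded in $L^1_{\rm loc}$. Hence, spatial mollifications of $U^r$ are precompact in $L^1_{\rm loc}$, and therefore $U^r$ is precompact in $L^2_{\rm loc}(\{t<0\})$.

The first three components of any limit form an element of $\cT_6$, so they vanish. The fourth component then solves the heat equation, with $L^6$ norm $O(|t|^{-1/4})$, so it vanishes as well. Thus, $U^r\to0$ in $L^2_{\rm loc}(\{t<0\})$. Theorem~\ref{thm:general} below implies that $u$ is constant, and (iii) fails.
\end{proof}

\section{Proof of Theorem~\ref{thm:liouville}}
We prove a stronger statement, which includes the case used above. The proof does not depend on the preceding section.

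\begin{theorem}[Liouville theorem]\label{thm:general}
Let $u=e_4+U$ be a steady flow satisfying~\eqref{eq:dirichlet}. Assume that either
\begin{enumerate}[(1)]
\item the upper limit in~\eqref{eq:dirichlet} is at most an absolute constant $\e_*$, or
\item $rU(rx,r^2t)\to0$ in $L^2_{\rm loc}(\{t<0\})$ as $r\to\infty$.
\end{enumerate}
Then $U\equiv0$.
\end{theorem}

We adapt the iteration of Caffarelli, Kohn, and Nirenberg~\cite{CKN}. The equation does not control the energy on individual slices $\{t={\rm const}\}$, so we use averages over isotropic boxes instead.

\begin{proof}
All radii below are powers of two. The cylinder $Q_r=B(r)\times]-r^2,r^2[$ is made up of $2r$ boxes $\beta=B(r)\times]jr,(j+1)r[$. Define
\[
A(r)=\frac1{r^2}\max_\beta\int_\beta|U|^2,\qquad
H(r)=\frac1r\int_{Q_r}|\nabla U|^2+\frac{|U|^2}{r^2},\qquad
D(r)=\frac1r\sum_\beta\big\lVert|U|^2+|P|\big\rVert_{L^2(\beta)},
\]
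as well as $W=A+H$ and $\cE(r)=\sup_{R\ge r}R^{-1}\int_{J_R}|\nabla U|^2$, where the supremum is over all real $R\ge r$. By Hardy's inequality in $x$, we have $H\le C\cE$. Clearly, $A(r)\le rH(r)$, and
\begin{equation}\label{eq:cubic}
\int_{Q_r}(|U|^2+|P|)|U|\le r^2A(r)^{\frac12}D(r).
\end{equation}

\emph{Step 1: The pressure.} We have $\norm U_{L^4(B(0,d))}^2\le Cd^{1/2}$ on large balls of $\R^4$, so the singular integral $\cP_1(U\otimes U)$ converges. It differs from $P$ by a harmonic function. Averaging the equation against dilates of a radial mollifier shows that this function has zero gradient. Thus, we may take $P=\cP_1(U\otimes U)$.

For each box, we use the Calder\'on-Zygmund and Sobolev inequalities on a slightly larger box and the kernel bound $C|X|^{-4}$ elsewhere. Summing over boxes, we obtain
\begin{equation}\label{eq:D}
D(r)\le CH(2r)+C\sum_{k\ge1}8^{-k}r^{-3}\int_{B(2^kr)\times\{|t|<r^2+2^kr\}}|U|^2.
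\end{equation}
The $k$th term is bounded by a constant times each of $2^{-k/2}\cE(r)$, $2^{-k}A(2^kr)$, and $H(2^kr)$. In particular,
\begin{equation}\label{eq:Dbounds}
r^{-3}\int_{Q_r}|P|\le CD(r)\le C\cE(r),\qquad
D(r)\le C\overline W(r),
\end{equation}
where $\overline W(r)=\sup_{k\ge0}2^{-k/2}W(2^kr)$.

\emph{Step 2: Local energy.} For every test function $\Psi$,
\begin{equation}\label{eq:lei}
\int|\nabla U|^2\Psi=\frac12\int|U|^2(\p_t+\Delta_x+\p_t^2)\Psi+\int\Big(\frac{|U|^2}2+P\Big)U\cdot\nabla\Psi.
\end{equation}
Let $1\le s\le r/2$, and fix a box $\beta$ of $Q_s$. We take $\Psi$ to be the product of three factors. The first is the backward heat kernel $s^3(4s^2-t)^{-3/2}\exp\big(-\frac{|x|^2}{4(4s^2-t)}\big)$. The second is a cutoff at scale $r$ which equals one on $B(r/2)\times\{t\ge-r^2/2\}$ and vanishes for $|x|\ge r$ and for $t\le-r^2$. The third is a non-increasing function of $t$ which falls from one to zero over the three intervals of length $s$ centered at $\beta$. We choose it to be at least $c$ on $\beta$, with derivative at most $-c/s$ there.

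The derivative of the third factor controls $s^{-1}\int_\beta|U|^2$. The heat operator on the first two factors contributes at most $Cs(s/r)^2H(r)$. The term $\p_t^2\Psi$ contributes at most $C(r/s)^3A(r)$. Using~\eqref{eq:cubic} and varying $\beta$, we arrive at
\begin{equation}\label{eq:iteration}
W(s)\le C\Big(\frac sr\Big)^2H(r)+C\Big(\frac rs\Big)^4\Big(\frac{A(r)}r+A(r)^{\frac12}D(r)\Big).
\end{equation}
With $s=r/2$, this gives $W(r/2)\le\frac14W(r)+C(\cE+\cE^2)(r)$. Since $W(r)=O(r)$, iteration yields
\begin{equation}\label{eq:Wbound}
W(r)\le C(\cE+\cE^2)(r).
\end{equation}

\emph{Step 3: Smallness implies triviality.} By~\eqref{eq:Dbounds} and~\eqref{eq:iteration}, for dyadic $\theta<1$ and $r\ge\theta^{-1}$,
\[
\overline W(\theta r)\le C\Big(\theta^{\frac12}+\theta^{-4}\big(r^{-1}+\overline W(r)^{\frac12}\big)\Big)\overline W(r).
\]
Hence, there are absolute constants $\theta,\e_0,r_0$ such that $\overline W(\theta r)\le\frac12\overline W(r)$ whenever $r\ge r_0$ and $\overline W(r)\le\e_0$. Suppose that $\limsup_{r\to\infty}W(r)<\e_0$. Starting from the radius $\theta^{-n}r$ with $n$ large, we find $\overline W(r)\le2^{-n}\e_0$ for every $r\ge r_0$. Therefore, $U\equiv0$. In view of~\eqref{eq:Wbound}, this settles case (1).

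\emph{Step 4: Case (2).} We claim that $H(r)\to0$. Fix an integer $n$, and let $s=2^jr$ with $1\le j\le n$. In~\eqref{eq:lei}, take $\Psi=\chi(x/s)\varphi(t/r^2)$. Here, $\chi\ge0$ is supported in $B(1)$ and equals one on $B(1/2)$. The function $\varphi\ge0$ is supported in $]-3,2[$, is non-increasing on $[-2,2]$, and satisfies $\varphi\ge c$ and $\varphi'\le-c$ on $[-1,1]$.

Let $\mathcal A_s=\{s/2<|x|<s,\ |t|<3r^2\}$. By the hypothesis, the region where $\varphi'>0$ contributes $o(r)$. The remaining terms involving $\p_t^2\Psi$ and $U_4\p_t\Psi$ are bounded as $r\to\infty$, by~\eqref{eq:cubic},~\eqref{eq:Dbounds}, and~\eqref{eq:Wbound}. Thus,
\begin{equation}\label{eq:annulus}
c\,rH(r)\le o(r)+\frac C{s^2}\int_{\mathcal A_s}|U|^2+CA(s)^{\frac12}\sum_{\beta}\big\lVert|U|^2+|P|\big\rVert_{L^2(\beta\cap\mathcal A_s)},
\end{equation}
where $\beta$ ranges over the boxes of $Q_s$.

We estimate the sum as in~\eqref{eq:D}, except that the Calder\'on-Zygmund inequality is used only for sources in $\{s/4<|x|<2s\}$. The kernel bound assigns to $|U|^2$ the weight $Cs^{-2}$ inside this annulus and the weight $Cs|x|^{-3}$ outside it. Sources with $|t|>4r^2$ lie at distance at least $r^2$ and contribute a bounded amount. Consequently,
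\[
rH(r)\le o(r)+C'\int_{J_{2r}}\min\Big\{\frac{|x|}s,\frac s{|x|}\Big\}\Big(|\nabla U|^2+\frac{|U|^2}{|x|^2}\Big),
\]
where $C'$ depends only on $\cE(1)$. The sum of the weights over $j$ is bounded independently of $n$. Averaging in $j$ and applying Hardy's inequality, we obtain $\limsup_{r\to\infty}H(r)\le C''/n$, with $C''$ independent of $n$. This proves the claim.

Now~\eqref{eq:D} and dominated convergence give $D(r)\to0$. Then~\eqref{eq:iteration} with $s=r/2$ gives $W(r)\to0$, and Step~3 completes the proof.
\end{proof}

We end with two comments on what remains open.

\begin{remark}\label{rmk:end}
Downstream, our steady flow plays the role of a continuation of $v$ past its singularity. Such a continuation starts from large scale-critical data, and we control it only through its energy. If it forms further singularities, possibly of Type~II, then $u$ might be unbounded along a sequence with $t\to+\infty$. Excluding this for one of our flows would show that Type~I singularities produce non-constant \emph{bounded} steady solutions in $\R^n$ for all $n\ge4$.

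The spatial decay of $v$ is what makes the linearized evolution quasi-compact in Lemma~\ref{lem:inverse}. For this reason, our argument does not cover the endpoints $L^{3,\infty}$ and $L^\infty$, or the weaker notion of Type~I defined by scaled energies in~\cite{AB}.
\end{remark}

\end{document}
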